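\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Everywhere regularity for steady three-dimensional flows\\ of power-law fluids with $\frac32\le p\le 3$}
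\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the interior regularity problem for the $p$-Stokes system
\[
-\dv\big(|Du|^{p-2}Du\big)+\nabla\pi=0,\qquad \dv u=0\qquad\text{in }\Omega\subset\R^3,
\]
where $Du$ is the symmetric gradient. For $\frac32\le p\le3$, we prove that every weak solution has a H\"older continuous gradient and a H\"older continuous pressure. There is no smallness assumption and no exceptional set. The result holds for every shear-dependent viscosity whose local exponent stays in this interval, and it persists with the convective term if $p>\frac95$. In particular, it covers steady flows in the Smagorinsky model. The proof relies on an explicit nonlocal null Lagrangian: a scale-invariant bilinear form that vanishes on equilibrated stresses and incompressible strains, and is coercive on pairs related by the constitutive law.
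\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^3$ be open and let $\M$ be the space of symmetric traceless $3\times3$ matrices. This paper concerns the generalized Stokes system
\begin{equation}\label{stokes}
\begin{cases}
-\dv S(Du)+\nabla\pi=0&\text{in }\Omega,\\
\dv u=0&\text{in }\Omega,
\end{cases}
\qquad S(A)=\mu(|A|)A,
\end{equation}
where $u:\Omega\to\R^3$ is the velocity, $Du=\frac12(\nabla u+\nabla u^T)$, $\pi$ is the pressure and $\mu:(0,\infty)\to(0,\infty)$ is the viscosity. It is the Euler--Lagrange system of
\[
\int_\Omega\varphi(|Du|)\dd x,\qquad \varphi(s)=\int_0^s\mu(r)\,r\dd r,
\]
among divergence-free fields. The choice $\mu(s)=s^{p-2}$ gives the $p$-Stokes system. As usual, we measure regularity through
\[
V(A)=\sqrt{\mu(|A|)}\,A,
\]
with $S(0)=V(0)=0$. We address two questions.

\medskip
\noindent\textbf{Question 1 (regularity of slow flows):} \emph{is $V(Du)$, and hence $\nabla u$, locally H\"older continuous for every weak solution of \eqref{stokes}?}

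\medskip
\noindent\textbf{Question 2 (forces and inertia):} \emph{does the same hold when a body force and the convective term are added?}

\medskip
Question 1 is stated as an open problem by Diening, Kaplick\'y and Schwarzacher \cite[Sections 1 and 3.3]{DKS}. We answer it positively for $\frac32\le p\le3$. The resulting decay estimate then answers Question 2 by comparison, under the usual subcriticality condition $p>\frac95$ for the convective term.

\subsection{Motivation}

i) Fluids with $p<2$ are shear-thinning and fluids with $p>2$ are shear-thickening. Their mathematical theory goes back to Ladyzhenskaya \cite{Lad}. The viscosity $\mu(s)=\mu_0+\mu_1s$, which corresponds to $p=3$, is Smagorinsky's model of turbulence \cite{Sma}. Since the viscosity depends on $Du$, continuity of $Du$ is the step that makes linear regularity theory applicable to these models.

\medskip
ii) The homogeneous system sets the limits of the nonlinear Calder\'on--Zygmund theory. Diening and Kaplick\'y \cite{DK} transfer integrability from the force to the stress, but in three dimensions only up to the exponent $3p'$. The BMO and Campanato estimates of \cite{DKS} are restricted to the plane. As explained there, what is missing in higher dimensions is a decay estimate for the oscillation of $V(Du)$. Theorem~\ref{main} below provides it.

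\subsection{Relation with Uhlenbeck's theorem}

i) If the pressure is dropped and $Du$ is replaced by $\nabla u$, one obtains the $p$-Laplace system. Its solutions are $C^{1,\alpha}$, by Uhlenbeck \cite{Uhl} for $p\ge2$ and by \cite{AF,Tol} for $p<2$. The proofs use that the energy density is a subsolution of a scalar elliptic equation. Some structure is necessary: \v Sver\'ak and Yan \cite{SY} found non-Lipschitz minimizers of smooth uniformly convex functionals in three dimensions. For uniformly elliptic systems whose ellipticity ratio is small enough, Koshelev \cite{Kos} obtained regularity from estimates with singular weights. That condition fails for a power law with $p\ne2$, because $\sup\mu/\inf\mu=\infty$.

\medskip
ii) No such subsolution is known for \eqref{stokes}. The available estimates give $V(Du)\in W^{1,2+\delta}_{\rm loc}$ for some small $\delta>0$ \cite{DK}. This suffices in the plane; see \cite{KMS,DKS}. In three dimensions one has regularity outside a closed null set, under various hypotheses \cite{FS,ABF}, and $C^{1,\alpha}$ regularity for nondegenerate shear-thinning laws with small data \cite{CG}. Crispo and Maremonti \cite{CM} obtained H\"older continuous gradients for a modified system in the whole space, with the full gradient and $p<2$. Recent Sobolev estimates for the symmetric $p$-Laplace system, which has no pressure, can be found in \cite{Sym}. We know of no earlier everywhere regularity theorem for arbitrary local solutions of the three-dimensional $p$-Stokes system with $p\ne2$.

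\section{Main results}

Our only standing assumption is
\begin{equation}\tag{H}\label{H}
\Big(\frac{s'}s\Big)^{-1/2}\le\frac{\mu(s')}{\mu(s)}\le\frac{s'}s\qquad\text{for all }0<s\le s'.
\end{equation}
It holds for the power law, Carreau--Yasuda and Smagorinsky viscosities
\[
\mu(s)=\mu_0+\mu_1(s_0^a+s^a)^{\frac{p-2}a},\qquad \mu_0,s_0\ge0,\quad\mu_1,a>0,\quad \tfrac32\le p\le3 .
\]
A \emph{weak solution} is a divergence-free field $u\in W^{1,1}_{\rm loc}(\Omega,\R^3)$ with $V(Du)\in L^2_{\rm loc}(\Omega)$ which satisfies the equation against divergence-free test fields. We write $(f)_B$ for the mean of $f$ over a ball $B$.

\subsection{Regularity for the homogeneous system}

\begin{theorem}\label{main}
There exist absolute constants $\alpha\in(0,1)$ and $C>0$ with the following property. Assume \eqref{H}, let $u$ be a weak solution of \eqref{stokes} and set $V=V(Du)$. Then, for all concentric balls $B_r\subset B_R\Subset\Omega$,
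\begin{equation}\label{decay}
\int_{B_r}|V-(V)_{B_r}|^2\dd x\le C\Big(\frac rR\Big)^{3+2\alpha}\int_{B_R}|V-(V)_{B_R}|^2\dd x .
\end{equation}
Consequently $V\in C^{0,\alpha}_{\rm loc}(\Omega)$, both $\nabla u$ and $\pi$ belong to $C^{0,2\alpha/3}_{\rm loc}(\Omega)$, and
\begin{equation}\label{sup}
\sup_{B_{R/2}}|V|^2\le C\,(|V|^2)_{B_R}.
\end{equation}
\end{theorem}

Taking $\mu(s)=s^{p-2}$, and letting $R\to\infty$ in \eqref{decay} for the last assertion, we obtain:

\begin{corollary}
Let $\frac32\le p\le3$. Every weak solution of the $p$-Stokes system in $\Omega\subset\R^3$ has a locally H\"older continuous gradient. If $\Omega=\R^3$ and $Du$ is bounded, then $u$ is affine.
\end{corollary}

\begin{remark}
The interval $[\frac32,3]$ enters through the inequality $|p-2|/p\le\frac13$. We do not claim that it is optimal. The proof does not decide Question 1 for other exponents or in higher dimensions, and it does not address boundary regularity.
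\end{remark}

\subsection{Forces and the convective term}

\begin{theorem}\label{force}
Assume \eqref{H}, and let $\bG$ be a locally H\"older continuous symmetric matrix field. If $u$ is a weak solution of
\begin{equation}\label{forced}
-\dv S(Du)+\nabla\pi=-\dv\bG,\qquad\dv u=0\qquad\text{in }\Omega,
\end{equation}
then $\nabla u$ and $\pi$ are locally H\"older continuous.
\end{theorem}

\begin{theorem}\label{NS}
Assume \eqref{H}, and assume that $\mu(s)\ge cs^{p-2}$ for $s\ge1$, with $c>0$ and $p>\frac95$. Let $f\in L^q_{\rm loc}(\Omega,\R^3)$ with $q>3$. If $u$ is a weak solution of
\[
\dv(u\otimes u)-\dv S(Du)+\nabla\pi=f,\qquad\dv u=0\qquad\text{in }\Omega,
\]
then $\nabla u$ and $\pi$ are locally H\"older continuous.
\end{theorem}

\subsection{The null Lagrangian}\label{defs}

To prove Theorem~\ref{main}, we estimate $\int|\nabla V|^2|x|^{-1}\dd x$. In three dimensions this integral is invariant under dilations, so we use the coordinates $x=e^t\omega$ on the cylinder $\cC=\R\times\Sp$. The sphere carries its invariant probability measure. Let $\cX$ be the space of $F\in H^1_{\rm loc}(\cC,\M)$ such that
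\[
[F]^2:=\int_{\cC}|\partial_tF|^2+|\nabla_\omega F|^2=\frac1{4\pi}\int_{\R^3}\frac{|\nabla F|^2}{|x|}\dd x<\infty .
\]
We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the scalar product and norm of $\cH=L^2(\Sp,\M)$.

\paragraph{Decomposition on the sphere.} The group $O(3)$ acts on $\cH$ by $(Q\cdot F)(\omega)=QF(Q^T\omega)Q^T$. The Clebsch--Gordan rule gives an orthogonal decomposition
\[
\cH=\bigoplus_{\ell\ge0}\ \bigoplus_{|\ell-2|\le j\le\ell+2}\cH_{\ell j}.
\]
The entries of a field in $\cH_{\ell j}$ are spherical harmonics of degree $\ell$, and $\cH_{\ell j}$ is an irreducible representation of $SO(3)$ of dimension $2j+1$. The element $-I$ acts on it by $(-1)^\ell$. The constant fields form $\cH_{02}$.

Let $Z_a\omega=e_a\times\omega$ for $a=1,2,3$, and let $L_a$ be the derivative along $Z_a\omega$. We use the spin--orbit operator
\[
TF=\sum_{a=1}^3\big(Z_a(L_aF)-(L_aF)Z_a\big).
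\]

\paragraph{The nonlocal term.} For $\tau\in\R$, set
\begin{equation}\label{k}
k_{\ell j}(\tau)=
\begin{cases}
0&\text{if }\ell=j+2,\\[2pt]
2&\text{if }\ell=j\pm1,\\[2pt]
\dfrac{3(j+3)(2j+3)}{\tau^2+(j+3)^2}&\text{if }\ell=j,\\[10pt]
\dfrac{3(2j+1)\big(7\tau^2-3(j-2)(j+3)\big)}{(\tau^2+(j+1)^2)(\tau^2+(j+3)^2)}&\text{if }\ell=j-2.
\end{cases}
\end{equation}
For $F\in\cX+L^2(\cC,\M)$, let $\widehat F_{\ell j}$ be the unitary Fourier transform in $t$ of its $\cH_{\ell j}$ component, restricted to $\tau\ne0$. By the Poincar\'e inequality on $\Sp$, the part of $F$ with $\ell\ge1$ is square integrable. Moreover $\min(1,|\tau|)\widehat F_{02}\in L^2$. The $k_{\ell j}$ are uniformly bounded and $k_{02}(\tau)=O(\tau^2)$. Hence
\[
\cK(F,G)=\sum_{\ell,j}\int_\R k_{\ell j}(\tau)\operatorname{Re}\langle\widehat F_{\ell j},\widehat G_{\ell j}\rangle\dd\tau
\]
is a symmetric bilinear form on $\cX+L^2$. For $F,G\in\cX$ we define
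\begin{equation}\label{A}
\cA(F,G)=\int_\R\Big(\langle\partial_tF,\partial_tG\rangle+\langle\nabla_\omega F,\nabla_\omega G\rangle-\langle F,TG\rangle\Big)\dd t-\cK(F,G).
\end{equation}
We have $|\cA(F,G)|\le C[F][G]$. In particular, $\cA$ does not change when constants are added to its arguments.

The first property of $\cA$ uses only the linear differential constraints.

\begin{proposition}\label{null}
Let $F,G\in H^1(\R^3,\M)\cap\cX$ have compact support. Assume that $\dv F=\nabla q$ and $G=Dv$ with $\dv v=0$, where $q\in L^2$ and $v\in H^1$ have compact support. Then $\cA(F,G)=0$.
\end{proposition}

The second property uses only the constitutive law. We call $\mu$ \emph{truncated} if it is constant near $0$ and constant near $\infty$.

\begin{proposition}\label{coercive}
If $\mu$ is truncated and satisfies \eqref{H}, then
\[
\cA(S(E),E)\ge\frac1{1800}\,[V(E)]^2\qquad\text{for every }E\in\cX .
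\]
\end{proposition}

The pressure appears in neither \eqref{A} nor Proposition~\ref{coercive}. This avoids pressure estimates with the weight $1/\mu(|Du|)$, about which little is known in advance.

Null Lagrangians adapted to the divergence constraint were used for a semilinear Stokes system by Ignat and Monteil \cite{IM}. The use of a singular weight follows Koshelev \cite{Kos}, and the final iteration is Widman's hole-filling argument \cite{Wid}. Our treatment of the local terms of $\cA$ is the substitution familiar from the theory of $L^p$-dissipative operators; see \cite{CiM}. The main work is to construct and estimate $\cK$.

\subsection{Structure of the paper}
Section~\ref{secA} proves Propositions~\ref{null} and~\ref{coercive}. In Section~\ref{secR} we localize them, remove the truncation and prove the three theorems. Appendix~\ref{appA} contains an interpolation inequality on the sphere. Appendix~\ref{appB} contains the elementary bounds on \eqref{k}.

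\section{Properties of the null Lagrangian}\label{secA}

\subsection{Some preliminaries}

\paragraph{About the constitutive law.} By \eqref{H}, both $\varphi'$ and its inverse have growth exponents between $\frac12$ and $2$. Thus $\varphi$ and its convex conjugate $\varphi^*$ are doubling, and
\begin{equation}\label{orlicz}
\varphi(|A|)\simeq\varphi^*(|S(A)|)\simeq|V(A)|^2,\qquad ab\le\delta\varphi(a)+C_\delta\varphi^*(b),
\end{equation}
with constants independent of $\mu$. Define $m$ by $m(s\sqrt{\mu(s)})=\sqrt{\mu(s)}$, and set $\Phi_\pm(W)=m(|W|)^{\pm1}W$. Then $S(A)=\Phi_+(V(A))$ and $A=\Phi_-(V(A))$. Assumption \eqref{H} becomes
\begin{equation}\label{third}
\Big|\log\frac{m(r)}{m(r')}\Big|\le\frac13\Big|\log\frac r{r'}\Big|\qquad(r,r'>0).
\end{equation}
If $R=|W|\ge|W'|>0$, then $|W'|\big((R/|W'|)^{1/3}-1\big)\le\frac13|W-W'|$. Therefore
\begin{equation}\label{Phi}
|\Phi_\pm(W)-\Phi_\pm(W')|\le\tfrac43\,m(1)^{\pm1}\max(R^{1/3},R^{-1/3})\,|W-W'|.
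\end{equation}
In particular, $\Phi_\pm$ are locally $\frac23$-H\"older continuous. If $\mu$ is truncated, they are bi-Lipschitz, and $\log m$ extends to a Lipschitz function on $[0,\infty)$.

Let $S=mV$ and $E=V/m$ with $m=m(|V|)$. For any directional derivative $\partial$, we have $\partial S:\partial E=|\partial V|^2-|V|^2(\partial\log m)^2$. By \eqref{third},
\begin{equation}\label{pointwise}
\tfrac89|\partial V|^2\le\partial S:\partial E\le|\partial V|^2 .
\end{equation}
Integration along a segment gives
\begin{equation}\label{monotone}
(S(A)-S(B)):(A-B)\ge\tfrac89|V(A)-V(B)|^2 .
\end{equation}
Since $V:(Z_aV-VZ_a)=0$, the derivatives of $m$ drop out of $S:TE$, and
\begin{equation}\label{spin}
S:TE=V:TV .
\end{equation}

\paragraph{About the symbol of $\cA$.} Set $\lambda_\ell=\ell(\ell+1)$. The action of $SO(3)$ on $\cH$ is generated by the operators $F\mapsto Z_aF-FZ_a-L_aF$. Its Casimir operator is therefore $-\Delta_\omega+6+2T$, and it equals $\lambda_j$ on $\cH_{\ell j}$. It follows that
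\begin{equation}\label{symbol}
\cA(F,G)=\sum_{\ell,j}\int_\R a_{\ell j}\operatorname{Re}\langle\widehat F_{\ell j},\widehat G_{\ell j}\rangle\dd\tau,
\end{equation}
where
\[
a_{\ell j}=\tau^2+b_{\ell j}-k_{\ell j}(\tau),\qquad b_{\ell j}=\tfrac32\lambda_\ell-\tfrac12\lambda_j+3 .
\]
For $\ell=j-2,\dots,j+2$, the values of $b_{\ell j}$ are, in this order,
\begin{equation}\label{b}
(j-2)(j-3),\quad(j-1)^2+2,\quad\lambda_j+3,\quad(j+2)^2+2,\quad(j+3)(j+4).
\end{equation}

The two nonconstant multipliers in \eqref{k} act by convolution in $t$. Partial fractions give their kernels:
\begin{gather}
\kappa_{jj}(h)=\tfrac32(2j+3)e^{-(j+3)|h|},\qquad
\kappa_{j-2,j}(h)=\alpha_je^{-(j+3)|h|}-\beta_je^{-(j+1)|h|},\label{kernels}\\
\alpha_j=\frac{15(2j+1)(2j+3)}{8(j+2)},\qquad\beta_j=\frac{3(2j-1)(2j+1)(5j+11)}{8(j+1)(j+2)}.\notag
\end{gather}
Here $j\ge1$ for the first kernel and $j\ge2$ for the second. Put $\kappa_{\ell j}=0$ for the other indices. Let $\kappa(h)$ be the symmetric operator on $\cH$ that equals $\kappa_{\ell j}(h)$ on $\cH_{\ell j}$, and let $\bar\kappa(h)=\sup_{\ell,j}|\kappa_{\ell j}(h)|$ be its norm.

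The next three lemmas are proved in the appendices.

\begin{lemma}\label{sphere}
If $g\in H^1(\Sp)$ is nonnegative and $\int_{\Sp}g^2=1$, then
\[
\int_{\Sp}(g^2-1)^2\le3\int_{\Sp}|\nabla_\omega g|^2 .
\]
\end{lemma}

\begin{lemma}\label{symbols}
We have $-\frac{52}{49}\le k_{\ell j}\le6$. Moreover, $k^*_{\ell j}:=27k_{\ell j}/(27-k_{\ell j})$ satisfies
\begin{equation}\label{lower}
\tau^2+b_{\ell j}-k^*_{\ell j}(\tau)\ge\tfrac8{15}\tau^2+\tfrac8{25}\lambda_\ell .
\end{equation}
\end{lemma}

\begin{lemma}\label{moments}
The kernels satisfy
\[
\sup_{\ell,j}\int_\R h^2e^{|h|}\kappa_{\ell j}^2\dd h\le\frac56,\qquad
\int_\R h^2\bar\kappa\dd h\le\frac75,\qquad
\int_\R h^4e^{|h|}\bar\kappa^2\dd h\le\frac{13}{10}.
\]
\end{lemma}

\subsection{Orthogonality of stresses and strains. Proof of Proposition~\ref{null}}

The two constraints make $F$ and $G$ orthogonal in $\dot H^{3/2}(\R^3)$. Dilations and orthogonal transformations preserve this space and both constraints, so the orthogonality holds frequency by frequency.

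\begin{proof}[Proof of Proposition~\ref{null}]
Since $|x|^{-1}$ is superharmonic, convolution with a radial mollifier is a contraction of $L^2(|x|^{-1}\dd x)$. Mollifications therefore converge for $[\,\cdot\,]$. They also preserve the constraints, so we may assume that $F,G,q,v\in C_c^\infty(\R^3)$.

\medskip
\noindent\textsc{Step 1: the $\dot H^{3/2}$ product on the cylinder.}
Let $\mathcal F$ be the unitary Fourier transform of $\R^3$ and $\mathcal Mf(z)=\int_0^\infty r^{z-1}f(r)\dd r$. If $Y$ is a spherical harmonic of degree $\ell$ and $f(r)Y(\omega)\in C_c^\infty(\R^3)$, then $\mathcal F(fY)=f^\sharp Y$, where
\[
\mathcal Mf^\sharp(z)=i^{-\ell}\,2^{z-3/2}\,\frac{\Gamma(\frac{\ell+z}2)}{\Gamma(\frac{\ell+3-z}2)}\,\mathcal Mf(3-z),\qquad0<\operatorname{Re}z<3 .
\]
This is the classical formula for the Fourier transform of $r^{-z}Y$; see \cite[Chapter IV, \S4]{SW}. The identity $\mathcal Mf(z)=-z^{-1}\mathcal M(rf')(z)$ continues it to the line $\operatorname{Re}z=3$, $z\neq 3$. Plancherel's theorem on that line gives
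\begin{gather}
\int_{\R^3}|\xi|^3\,\mathcal FF:\overline{\mathcal FG}\dd\xi=4\pi\sum_{\ell,j}\int_\R g_\ell(\tau)\langle\widehat F_{\ell j},\widehat G_{\ell j}\rangle\dd\tau,\label{H32}\\
g_\ell(\tau)=8\,\bigg|\frac{\Gamma(\frac{\ell+3+i\tau}2)}{\Gamma(\frac{\ell+i\tau}2)}\bigg|^2,\qquad\text{so that}\qquad
\frac{g_{\ell+2}(\tau)}{g_\ell(\tau)}=\frac{\tau^2+(\ell+3)^2}{\tau^2+\ell^2}.\label{ratio}
\end{gather}

\noindent\textsc{Step 2: separation of frequencies.}
The integrand on the left of \eqref{H32} vanishes, because $(\mathcal FF)\xi$ is parallel to $\xi$ and $\xi\cdot\mathcal Fv=0$.

The hypotheses on $G$ are preserved by the action of $O(3)$ and by translations in $t$. Averaging against a character of $O(3)$, we may replace $G$ by its component with a given $j$ and a given parity of $\ell$. Translating it by $h$ then gives
\[
\int_\R e^{ih\tau}\sum_{\ell\equiv\epsilon\ ({\rm mod}\ 2)}g_\ell\,\langle\widehat F_{\ell j},\widehat G_{\ell j}\rangle\dd\tau=0\qquad\text{for all }h\in\R,\ j\ge0,\ \epsilon\in\{0,1\}.
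\]
The sum under this integral is an $L^1$ function, so it vanishes for a.e.\ $\tau$.

\medskip
\noindent\textsc{Step 3: comparison of the symbols.}
By \eqref{symbol}, it suffices to show that $a_{\ell+2,j}/a_{\ell j}$ equals the ratio in \eqref{ratio}. From \eqref{k} and \eqref{b} we get
\begin{gather*}
a_{j-1,j}=\tau^2+(j-1)^2,\qquad a_{j+1,j}=\tau^2+(j+2)^2,\qquad a_{j+2,j}=\tau^2+(j+3)(j+4),\\
a_{jj}=\frac{\tau^2+j^2}{\tau^2+(j+3)^2}\,a_{j+2,j},\qquad
a_{j-2,j}=\frac{\tau^2+(j-2)^2}{\tau^2+(j+1)^2}\,a_{jj},
\end{gather*}
as required. With $x=\tau^2$, the last equality is the polynomial identity
\begin{multline*}
\big(x+(j-2)(j-3)\big)\big(x+(j+1)^2\big)\big(x+(j+3)^2\big)\\
-\big(x+(j+3)(j+4)\big)\big(x+j^2\big)\big(x+(j-2)^2\big)=3(2j+1)\big(7x-3(j-2)(j+3)\big).
\end{multline*}
This completes the proof.
\end{proof}

\subsection{Coercivity. Proof of Proposition~\ref{coercive}}

The local terms of $\cA$ are handled by \eqref{pointwise} and \eqref{spin}. For the nonlocal term, we compare the viscosity on each sphere with one reference value. We then estimate the error caused by the dependence of this value on the radius.

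\begin{proof}[Proof of Proposition~\ref{coercive}]
Write $S=S(E)$ and $V=V(E)$. Both belong to $\cX$. Set
\[
N_t=\int_{\cC}|\partial_tV|^2,\qquad N_\omega=\int_{\cC}|\nabla_\omega V|^2,\qquad\rho(t)=\|V(t,\cdot)\| .
\]
Since $|\dot\rho|\le\|\partial_tV\|$, we have
\begin{equation}\label{rho}
\int_\R|\rho(t+h)-\rho(t)|^2\dd t\le h^2N_t .
\end{equation}
Spheres on which $\rho=0$ contribute nothing to the expressions below, and we omit them when dividing by $\rho$.

\medskip
\noindent\textsc{Step 1: normalization on each sphere.}
Define
\[
\theta=\log\frac{m(|V|)}{m(\rho)},\qquad P=V\cosh\theta,\qquad M=V\sinh\theta,\qquad J=P-V .
\]
Then
\begin{equation}\label{PM}
S=m(\rho)(P+M),\qquad E=m(\rho)^{-1}(P-M).
\end{equation}
Let $y=\sinh^2\theta$ and $z=(\cosh\theta-1)^2$, so that $|M|^2=|V|^2y$ and $|J|^2=|V|^2z$. By \eqref{third},
\[
9|V|^2y\big(1+\tfrac43y\big)^2=|V|^2\sinh^2(3\theta)\le\frac{(|V|^2-\rho^2)^2}{4\rho^2}.
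\]
Lemma~\ref{sphere}, applied to $|V|/\rho$, gives
\begin{equation}\label{budget}
\int_{\cC}|V|^2y\big(1+\tfrac43y\big)^2\le\tfrac1{12}N_\omega .
\end{equation}
In particular, $M,J\in L^2(\cC)$ and $P\in\cX+L^2$.

\medskip
\noindent\textsc{Step 2: the main part of the nonlocal term.}
Define $\cR$ by
\begin{equation}\label{defR}
\cK(S,E)=\cK(P+M,P-M)+\cR=\cK(P,P)-\cK(M,M)+\cR .
\end{equation}
For $k<27$, completing the square gives $k|a+b|^2\le\frac{27k}{27-k}|a|^2+27|b|^2$. Let $\cK^*$ be the form with multipliers $k^*_{\ell j}$. By Lemma~\ref{symbols},
\begin{equation}\label{mainpart}
\cK(P,P)-\cK(M,M)\le\cK^*(V,V)+\int_{\cC}|V|^2\big(27z+\tfrac{52}{49}y\big).
\end{equation}

\noindent\textsc{Step 3: a formula for the remainder.}
In Steps 3 and 4, a prime denotes evaluation at $t'$, kernels are evaluated at $t-t'$, and double integrals are over $(t,t')\in\R^2$. Set
\[
\vartheta=\log\frac{m(\rho)}{m(\rho')},\qquad d=\rho'-\rho .
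\]
The factors $m(\rho)^{\pm1}$ in \eqref{PM} cancel in every product of $S$ and $E$ taken on the same sphere. Hence the constant multipliers do not contribute to $\cR$. It follows that $\cR$ is the integral of the symmetrization in $(t,t')$ of
\[
(e^\vartheta-1)\langle P+M,\kappa(P'-M')\rangle .
\]
For $\ell\ge1$ this is the convolution formula for $\cK$. The sum over $(\ell,j)$ passes under the integral because $|e^\vartheta-1|\le C_{\mu,V}|t-t'|^{1/2}$ and $|h|^{1/2}\bar\kappa(h)$ is integrable, by \eqref{majorant} below. For $\ell=0$, the kernel has integral zero. That part of $\cK(F,G)$ therefore equals
\begin{equation}\label{zeromode}
-\frac12\iint\kappa_{02}\,\langle F_{02}-F'_{02},G_{02}-G_{02}'\rangle ,
\end{equation}
and the products taken on the same sphere cancel again.

Put $W=\frac12(P+V)$. Expanding, and exchanging $t$ with $t'$ where needed, we find
\begin{multline}\label{R}
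\cR=\iint(\cosh\vartheta-1)\langle V,\kappa V'\rangle+2\sinh\vartheta\,\langle M,\kappa P'\rangle\\
+(\cosh\vartheta-1)\big(2\langle J,\kappa W'\rangle-\langle M,\kappa M'\rangle\big).
\end{multline}
The estimates below show that this integral converges absolutely.

Let $s=\sinh^2(\vartheta/2)$. By \eqref{third},
\[
\sinh^2\vartheta+\tfrac53(\cosh\vartheta-1)^2=4s\big(1+\tfrac83s\big)\le\tfrac49\sinh^2\frac{3\vartheta}2\le\frac{d^2}{9\rho\rho'} .
\]
In particular, $\rho\rho'(\cosh\vartheta-1)=2s\rho\rho'\le d^2/18$. By the Cauchy--Schwarz inequality, the last two summands of \eqref{R} are together bounded by $\frac23|d|\sqrt{Y/(\rho\rho')}$, where
\[
Y=\langle M,\kappa P'\rangle^2+\tfrac65\langle J,\kappa W'\rangle^2+\tfrac3{10}\langle M,\kappa M'\rangle^2 .
\]
With the weight $w(h)=\frac65h^2e^{|h|}$, Young's inequality yields
\begin{equation}\label{R2}
|\cR|\le\iint\frac{\bar\kappa\,d^2}{18}+\frac{d^2}{9w}+\frac{wY}{\rho\rho'} .
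\end{equation}

\noindent\textsc{Step 4: estimate of the remainder.}
For two fields $F,G$, set
\[
\gamma_{F,G}(t,t')=\frac{w\,\langle F,\kappa G'\rangle^2}{\|F\|^2\|G'\|^2},
\]
with the value $0$ if the denominator vanishes. This is bounded by $w\|\kappa F\|^2/\|F\|^2$ and also by $w\|\kappa G'\|^2/\|G'\|^2$. Lemma~\ref{moments} gives $\int w\kappa_{\ell j}^2\le1$ for all $(\ell,j)$. Thus
\begin{equation}\label{schur}
\int\gamma_{F,G}\dd t'\le1,\qquad\int\gamma_{F,G}\dd t\le1,\qquad\gamma_{F,G}\le w\bar\kappa^2 .
\end{equation}

Let $\bar y=\|M\|^2/\rho^2$ and $\bar z=\|J\|^2/\rho^2$. Since $\|W\|^2\le\|P\|^2=\rho^2(1+\bar y)$,
\[
\frac{wY}{\rho\rho'}\le\rho\rho'\Big(\gamma_{M,P}\,\bar y(1+\bar y')+\tfrac65\gamma_{J,W}\,\bar z(1+\bar y')+\tfrac3{10}\gamma_{M,M}\,\bar y\bar y'\Big).
\]
We separate the two radii with $\rho'\le\rho+d_+$ and Young's inequality:
\begin{align*}
\rho\rho'\bar y&\le\rho^2\big(\bar y+\tfrac32\bar y^2\big)+\tfrac16d_+^2,&
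\rho\rho'\bar y\bar y'&\le\tfrac12(\rho\bar y)^2+\tfrac12(\rho'\bar y')^2,\\
\rho\rho'\bar z&\le\rho^2\big(\bar z+10\bar z^2\big)+\tfrac1{40}d_+^2,&
\rho\rho'\bar z\bar y'&\le5(\rho\bar z)^2+\tfrac1{20}(\rho'\bar y')^2 .
\end{align*}
Using \eqref{schur}, and $\iint w\bar\kappa^2d_+^2=\frac12\iint w\bar\kappa^2d^2$, we obtain
\[
\iint\frac{wY}{\rho\rho'}\le\int_\R\rho^2\Big(\bar y+\tfrac{143}{50}\bar y^2+\tfrac65\bar z+18\bar z^2\Big)\dd t+\frac{59}{600}\iint w\bar\kappa^2d^2 .
\]
By \eqref{rho} and Lemma~\ref{moments}, the three terms containing $d^2$ add up to at most
\[
\Big(\frac1{18}\cdot\frac75+\frac5{27}+\frac{59}{600}\cdot\frac65\cdot\frac{13}{10}\Big)N_t\le\frac5{12}N_t .
\]
The numbers $\bar y$ and $\bar z$ are the means of $y$ and $z$ for the probability measure $\rho^{-2}|V|^2\dd\omega$. Hence \eqref{R2} and Jensen's inequality give
\begin{equation}\label{R3}
|\cR|\le\tfrac5{12}N_t+\int_{\cC}|V|^2\Big(y+\tfrac{143}{50}y^2+\tfrac65z+18z^2\Big).
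\end{equation}

\noindent\textsc{Step 5: conclusion.}
Let $\xi=\tanh^2(\theta/2)$. Then $z=\xi y$ and $y=4\xi/(1-\xi)^2\ge4\xi+8\xi^2$. We deduce $\xi\le\frac1{160}+\frac y5$ and, from $\xi(1-\xi)^2\le\frac4{27}$, that $\xi^2\le\frac y{27}$. Therefore
\[
\tfrac{101}{49}y+\tfrac{143}{50}y^2+\tfrac{141}5z+18z^2\le y\Big(\tfrac94+\tfrac{17}2y+\tfrac23y^2\Big)\le\tfrac52\,y\big(1+\tfrac43y\big)^2 .
\]
The last inequality holds because $\frac14-\frac{11}6y+\frac{34}9y^2$ has negative discriminant. Combining this with \eqref{budget}, \eqref{defR}, \eqref{mainpart} and \eqref{R3}, we get
\[
\cK(S,E)\le\cK^*(V,V)+\tfrac5{12}N_t+\tfrac5{24}N_\omega .
\]
By \eqref{lower},
\[
N_t+N_\omega-\int_\R\langle V,TV\rangle\dd t-\cK^*(V,V)\ge\tfrac8{15}N_t+\tfrac8{25}N_\omega .
\]
Together with \eqref{pointwise} and \eqref{spin}, these two inequalities give
\[
\cA(S,E)\ge\Big(\frac8{15}-\frac19-\frac5{12}\Big)N_t+\Big(\frac8{25}-\frac19-\frac5{24}\Big)N_\omega=\frac{N_t}{180}+\frac{N_\omega}{1800}.\qedhere
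\]
\end{proof}

\section{Regularity of weak solutions}\label{secR}

\subsection{Localization}

The constants in this subsection must not depend on the truncation of $\mu$. The $H^1$ norms of the stress and the strain are not uniformly controlled by that of $V$. Their $H^{1/2}$ norms are, and this suffices for all cut-off errors.

\begin{lemma}\label{frac}
Assume \eqref{H} and $m(1)=1$. Let $V_0\in\M$ and $\cE>0$ satisfy $|V_0|^2+\cE=1$, and let $\|W-V_0\|_{H^1(B_1)}\le C_0\cE^{1/2}$. Then
\[
\|\Phi_\pm(W)-\Phi_\pm(V_0)\|_{H^{1/2}(B_1)}\le C\,\cE^{4/9}\,\|W-V_0\|_{L^2(B_1)}^{1/9}\le C\cE^{1/2},
\]
where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
The set $Z=\{|W|\le\frac14\}$ has measure at most $C\cE$. If $|V_0|\ge\frac12$, this is Chebyshev's inequality. Otherwise $\cE\ge\frac34$.

Let $W'$ be either $V_0$ or a translate $W(\cdot+h)$. In the second case, all norms are taken on $B_1\cap(B_1-h)$. With $R=\max(|W|,|W'|)$, \eqref{Phi} gives
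\[
|\Phi_\pm(W)-\Phi_\pm(W')|\le C\,\mathbf 1_Z|W-W'|^{2/3}+CR^{1/3}|W-W'| .
\]
By the Sobolev inequality, $\|R\|_6\le C$ and $\|W-W'\|_6\le C\cE^{1/2}$. H\"older's inequality and $\|\cdot\|_{9/4}\le\|\cdot\|_2^{5/6}\|\cdot\|_6^{1/6}$ then give
\[
\|\Phi_\pm(W)-\Phi_\pm(W')\|_2\le C|Z|^{1/6}\|W-W'\|_2^{2/3}+C\|W-W'\|_{9/4}\le C\cE^{1/6}\|W-W'\|_2^{2/3}.
\]
For translates, the right-hand side is at most $C\cE^{1/2}|h|^{2/3}$. Thus $\Phi_\pm(W)-\Phi_\pm(V_0)$ has $H^{3/5}$ norm at most $C\cE^{1/2}$, and $L^2$ norm at most $C\cE^{1/6}\|W-V_0\|_2^{2/3}$. Interpolating between these bounds proves the lemma.
\end{proof}

If $\mu$ is truncated, then $S$ is Lipschitz and strongly monotone. Weak solutions are then in $H^2_{\rm loc}$, by the method of difference quotients; see \cite{GM}.

\begin{proposition}\label{local}
Let $\mu$ be truncated and satisfy \eqref{H}. Let $u$ solve \eqref{stokes} in a neighborhood of $\overline{B_1}$, and set $V=V(Du)$. Then for every $\delta>0$,
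\begin{equation}\label{cacc0}
\int_{B_{1/2}}|\nabla V|^2\le\delta\int_{B_1}|\nabla V|^2+C_\delta\int_{B_1}|V-(V)_{B_1}|^2 .
\end{equation}
Moreover,
\begin{equation}\label{weighted}
\int_{B_1}\frac{|\nabla V|^2}{|x|}\le C\int_{B_1}|\nabla V|^2,
\end{equation}
provided that the left-hand side is finite. The constants do not depend on $\mu$ or $u$.
\end{proposition}

\begin{proof}
Let $\cE=\int_{B_1}|\nabla V|^2$, which we may assume positive, and $V_0=(V)_{B_1}$. Replacing $\mu$ by $a\mu(b\,\cdot)$ and $u$ by $u/b$ preserves the hypotheses and multiplies $V$ by $\sqrt a/b$. We choose $a,b>0$ so that $|V_0|^2+\cE=1$ and $m(1)=1$. Set
\[
S=\Phi_+(V)-\Phi_+(V_0),\qquad E=\Phi_-(V)-\Phi_-(V_0).
\]
By Lemma~\ref{frac} and the Poincar\'e inequality,
\begin{equation}\label{N}
\cN:=\|S\|_{H^{1/2}(B_1)}+\|E\|_{H^{1/2}(B_1)}\le C\cE^{4/9}\|V-V_0\|_2^{1/9}\le C\cE^{1/2}.
\end{equation}

\noindent\textsc{Step 1: a cut-off that preserves the differential constraints.}
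We use the Poincar\'e lemma of Costabel and McIntosh \cite{CMc}. On a ball, every closed form of positive degree with coefficients in $H^s$, $s\in\R$, has a primitive in $H^{s+1}$. The primitive is given by a linear operator which is independent of $s$ and bounded for every $s$.

The entries of $\nabla^2u$ are linear combinations of those of $\nabla E$, and $\nabla\pi=\dv S$. Subtract from $u$ the field $\Phi_-(V_0)x$ and a suitable rigid motion, and subtract a constant from $\pi$. We then have
\[
Du=E,\qquad\dv u=0,\qquad\|u\|_{H^{3/2}(B_1)}+\|\pi\|_{H^{1/2}(B_1)}\le C\cN .
\]
Thus $u=\curl\psi$ with $\|\psi\|_{H^{5/2}(B_1)}\le C\cN$.

The field $\sigma=S-\pi I$ is symmetric and divergence-free. Let $\curl$ and $\dv$ act on rows, and let $\Xi$ be the invertible map $\Xi A=A^T-(\operatorname{tr}A)I$. The field $\curl A$ is symmetric if and only if $\dv\Xi A=0$. Two applications of the Poincar\'e lemma therefore give a Beltrami potential:
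\[
\sigma=\curl\Xi^{-1}\curl\Psi,\qquad\|\Psi\|_{H^{5/2}(B_1)}\le C\cN .
\]
Every field of this form is symmetric and divergence-free.

Fix a radial $\zeta\in C_c^\infty(B_{3/4})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/2}$. Let $E^*=D\curl(\zeta\psi)$, and let $S^*$ be the traceless part of $\curl\Xi^{-1}\curl(\zeta\Psi)$. The pair $(S^*,E^*)$ satisfies the differential constraints of Proposition~\ref{null} and equals $(S,E)$ on $B_{1/2}$.

The differences $S^*-\zeta S$ and $E^*-\zeta E$ involve at most one derivative of the potentials, so they are bounded by $C\cN$ in $H^{3/2}(\R^3)$. Hence $\nabla S^*-\zeta\nabla S$ and $\nabla E^*-\zeta\nabla E$ are bounded by $C\cN$ in $H^{1/2}(\R^3)$. The fields $\zeta\nabla S$ and $\zeta\nabla E$ are bounded by $C\cN$ in $H^{-1/2}(\R^3)$. For every smooth function $\chi$, it follows that
\begin{equation}\label{comm}
\Big|\int\chi\,\nabla S^*:\nabla E^*-\int\chi\zeta^2\,\nabla S:\nabla E\Big|\le C_\chi\cN^2 .
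\end{equation}

\noindent\textsc{Step 2: proof of \eqref{cacc0}.}
The constraints and Plancherel's theorem give $\int\nabla S^*:\nabla E^*=0$. By \eqref{comm} with $\chi=1$ and \eqref{pointwise}, we have $\int_{B_{1/2}}|\nabla V|^2\le C\cN^2$. Now use \eqref{N} and Young's inequality.

\medskip
\noindent\textsc{Step 3: a cut-off that preserves the constitutive law.}
Assume that the left-hand side of \eqref{weighted} is finite, and set
\[
\widetilde V=V_0+\zeta(V-V_0),\qquad\widetilde S=\Phi_+(\widetilde V)-\Phi_+(V_0),\qquad\widetilde E=\Phi_-(\widetilde V)-\Phi_-(V_0).
\]
The four fields $S^*,E^*,\widetilde S,\widetilde E$ belong to $\cX$ and are supported in $B_{3/4}$. By Step 1 and Lemma~\ref{frac}, their $H^{1/2}$ norms are at most $C\cE^{1/2}$. Propositions~\ref{null} and~\ref{coercive} give
\begin{equation}\label{difference}
\frac1{7200\pi}\int_{B_{1/2}}\frac{|\nabla V|^2}{|x|}\le\cA(\widetilde S,\widetilde E)-\cA(S^*,E^*).
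\end{equation}
It remains to bound the right-hand side by $C\cE$.

The two pairs agree on $B_{1/2}$. In the difference of the local terms we may therefore insert a smooth radial factor which vanishes on $B_{1/4}$ and equals $1$ outside $B_{1/2}$. The weights are then smooth. The gradient terms are bounded by $C\cE$, by \eqref{pointwise} and \eqref{comm}. So are the terms containing the first order operator $T$, by the duality between $H^{1/2}$ and $H^{-1/2}$.

The difference of the nonlocal terms is $\cK(\widetilde S-S^*,\widetilde E)+\cK(\widetilde E-E^*,S^*)$. Each summand has the form $\cK(F,G)$, with $F$ supported in $\overline{B_{3/4}}\setminus B_{1/2}$. Split $G$ at $|x|=\frac14$. For the outer part, use the boundedness of $\cK$ on $L^2(\cC)$. The inner part is separated from the support of $F$. For it, use the kernels, including \eqref{zeromode}, and the bound $\bar\kappa(h)\le Ce^{-3|h|}$ for $|h|\ge\log2$, which follows from \eqref{majorant}. This gives
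\[
|\cK(F,G)|\le C\|F\|_{L^2(B_1)}\Big(\|G\|_{L^2(B_1)}+\int_{-\infty}^0e^{3t}\|G(t,\cdot)\|\dd t\Big)\le C\|F\|_{L^2(B_1)}\|G\|_{L^2(B_1)}\le C\cE .
\]
Since $|x|^{-1}\le2$ on $B_1\setminus B_{1/2}$, \eqref{difference} now implies \eqref{weighted}.
\end{proof}

\subsection{The decay estimate. Proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}]
In the first two steps we assume that $\mu$ is truncated.

\medskip
\noindent\textsc{Step 1: hole filling.}
By Fubini's theorem, for a.e.\ $x_0\in\Omega$ the integral
\[
I(r)=\int_{B_r(x_0)}\frac{|\nabla V|^2}{|x-x_0|}\dd x
\]
is finite whenever $B_r(x_0)\Subset\Omega$. Rescale \eqref{weighted}, and call its constant $C_1\ge1$. For $\lambda\in(0,1)$ we get
\[
I(r)\le\frac{C_1}r\int_{B_r(x_0)}|\nabla V|^2\le C_1\big(\lambda I(r)+I(r)-I(\lambda r)\big).
\]
With $\lambda=1/(2C_1)$, this gives $I(\lambda r)\le(1-\lambda)I(r)$. By iteration, there is an absolute $\alpha\in(0,1)$ such that
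\begin{equation}\label{morrey}
\int_{B_r(x_0)}|\nabla V|^2\le C\Big(\frac rR\Big)^{1+2\alpha}\int_{B_R(x_0)}|\nabla V|^2\qquad(r\le R).
\end{equation}
Both sides are continuous in $x_0$, so this holds for every center.

\medskip
\noindent\textsc{Step 2: the Caccioppoli inequality.}
Fix $B_R\Subset\Omega$ and set
\[
\Theta=\sup\Big\{r^2\int_{B_r(x)}|\nabla V|^2:\ B_{2r}(x)\subset B_R\Big\}<\infty .
\]
Cover such a ball $B_r(x)$ by a bounded number of balls $B_{r/4}(x_i)$ with $x_i\in B_r(x)$. Each $B_{r/2}(x_i)$ is again admissible in the supremum. Applying \eqref{cacc0} on these balls, we get
\[
\Theta\le C\delta\,\Theta+C_\delta\int_{B_R}|V-(V)_{B_R}|^2 .
\]
For small $\delta$, this yields $R^2\int_{B_{R/2}}|\nabla V|^2\le C\int_{B_R}|V-(V)_{B_R}|^2$. Together with \eqref{morrey} and the Poincar\'e inequality, it proves \eqref{decay} for $r\le R/2$. The case $r>R/2$ is immediate.

\medskip
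\noindent\textsc{Step 3: removal of the truncation.}
Let $\mu$ satisfy \eqref{H} and set $\mu_n(s)=\mu(\max\{1/n,\min\{s,n\}\})$. These viscosities are truncated and satisfy \eqref{H}. The associated functions $S_n,V_n,\varphi_n,\varphi_n^*$ converge locally uniformly to $S,V,\varphi,\varphi^*$.

Fix $B=B_R\Subset\Omega$. Let $u^\varepsilon=\eta_\varepsilon*u$ and $S^\varepsilon=\eta_\varepsilon*S(Du)$ be mollifications. Let $u_{n,\varepsilon}$ minimize $\int_B\varphi_n(|Dv|)$ among divergence-free fields $v\in u^\varepsilon+H_0^1(B)$. By Steps 1 and 2, applied on balls exhausting $B$, the field $V_n(Du_{n,\varepsilon})$ satisfies \eqref{decay}.

Both $S_n(Du_{n,\varepsilon})$ and $S^\varepsilon$ are orthogonal to $D(u_{n,\varepsilon}-u^\varepsilon)$ in $L^2(B)$. By \eqref{monotone}, \eqref{orlicz} and minimality,
\begin{align*}
\tfrac89\int_B|V_n(Du_{n,\varepsilon})-V_n(Du^\varepsilon)|^2&\le\int_B\big(S^\varepsilon-S_n(Du^\varepsilon)\big):D(u_{n,\varepsilon}-u^\varepsilon)\\
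&\le C\delta\int_B\varphi_n(|Du^\varepsilon|)+C_\delta\int_B\varphi_n^*\big(|S^\varepsilon-S_n(Du^\varepsilon)|\big).
\end{align*}
As $\varepsilon\to0$, the functions $\varphi^*(|S^\varepsilon-S(Du^\varepsilon)|)$ and $|V(Du^\varepsilon)-V(Du)|^2$ tend to zero a.e. By Jensen's inequality, they are bounded by $C(\eta_\varepsilon*|V(Du)|^2+|V(Du)|^2)$, which converges in $L^1(B)$. Hence they tend to zero in $L^1(B)$. Letting $n\to\infty$, then $\varepsilon\to0$, and then $\delta\to0$, we obtain
\[
\lim_{\varepsilon\to0}\limsup_{n\to\infty}\|V_n(Du_{n,\varepsilon})-V(Du)\|_{L^2(B)}=0 .
\]
So \eqref{decay} passes to the limit.

\medskip
\noindent\textsc{Step 4: conclusion.}
Campanato's characterization of H\"older spaces gives $V\in C^{0,\alpha}_{\rm loc}$ and \eqref{sup}. By \eqref{Phi}, $Du$ and $S(Du)$ belong to $C^{0,2\alpha/3}_{\rm loc}$. So do $\nabla u$ and $\pi$, by Schauder estimates for $\Delta u=2\dv Du$ and $\Delta\pi=\dv\dv S(Du)$.
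\end{proof}

\subsection{The inhomogeneous systems. Proof of Theorems~\ref{force} and~\ref{NS}}

From now on, constants may depend on $\mu$, on the solution and on the compact subset of $\Omega$ in which we work. We use the following iteration lemma \cite[Chapter III, Lemma 2.1]{Gia}. Let $0<b<a$, and let $\phi\ge0$ be nondecreasing with
\[
\phi(r)\le A\big((r/R)^a+\delta\big)\phi(R)+BR^b\qquad(r\le R\le R_0).
\]
If $\delta\le\delta_0(A,a,b)$, then $\phi(r)\le C(R_0^{-b}\phi(R_0)+B)\,r^b$.

For $0<\nu\le3$, we write $g\in M^s_\nu$ if $(|g|^s)_{B_r}\le Cr^{-\nu}$ for small balls, locally uniformly in $\Omega$.

\begin{lemma}\label{transfer}
Assume \eqref{H}. If $u$ is a weak solution of \eqref{forced} and $\varphi^*(|\bG|)\in M^1_\nu$, then $V(Du)\in M^2_\nu$.
\end{lemma}

\begin{proof}
We may assume $\nu<3$. Given $B_R\Subset\Omega$, let $v$ minimize $\int_{B_R}\varphi(|Dv|)$ among divergence-free fields in $u+W_0^{1,3/2}(B_R)$. It exists by Korn's inequality, it solves \eqref{stokes} in $B_R$, and
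\[
\int_{B_R}\varphi(|Du-Dv|)+|V(Dv)|^2\le C\int_{B_R}|V(Du)|^2 .
\]
We may test both equations with $u-v$. For the equation of $u$, extend this field by zero and mollify. By \eqref{monotone}, for every constant symmetric matrix $\bG_0$,
\begin{equation}\label{compare}
\int_{B_R}|V(Du)-V(Dv)|^2\le\tfrac98\int_{B_R}|\bG-\bG_0|\,|Du-Dv| .
\end{equation}
Take $\bG_0=0$, use \eqref{orlicz}, and apply \eqref{sup} to $v$. This gives
\[
\int_{B_r}|V(Du)|^2\le C\Big(\frac{r^3}{R^3}+\delta\Big)\int_{B_R}|V(Du)|^2+C_\delta R^{3-\nu},
\]
and the iteration lemma applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{force}]
Let $\beta\in(0,\alpha]$ be a local H\"older exponent of $\bG$, and set $V=V(Du)$. Lemma~\ref{transfer} gives $V\in M^2_{\beta/2}$. Use \eqref{compare} with $\bG_0=(\bG)_{B_R}$, together with $s\le C(1+\varphi(s))$. We find
\[
\int_{B_R}|V-V(Dv)|^2\le CR^\beta\int_{B_R}(1+|V|^2)\le CR^{3+\beta/2}.
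\]
By \eqref{decay} for $v$, the nondecreasing function $\phi(r)=\int_{B_r}|V-(V)_{B_r}|^2$ satisfies
\[
\phi(r)\le C(r/R)^{3+2\alpha}\phi(R)+CR^{3+\beta/2}.
\]
Hence $\phi(r)\le Cr^{3+\beta/2}$, and $V$ is locally H\"older continuous. We conclude as in Step 4 above, now with $\Delta\pi=\dv\dv(S(Du)-\bG)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{NS}]
Solve $-\Delta z=f$ locally. Then $u$ satisfies \eqref{forced} with
\[
\bG=u\otimes u+2Dz-(\dv z)I .
\]
Since $q>3$, $\nabla z$ is H\"older continuous. By Theorem~\ref{force}, it suffices to show that $u$ is H\"older continuous.

After decreasing $p$, we may assume $\frac95<p\le2$. We have
\[
|Du|^p\le C(1+|V(Du)|^2),\qquad\varphi^*(s)\le C(1+s^{p'}),\qquad\lambda:=2p'\,\frac{3-p}{3p}<1 .
\]
By the Korn and Sobolev inequalities, $u\in M_3^{2p'}$. Since $\Delta u=2\dv Du$, the field $u$ is locally the sum of a harmonic function and a convolution of a cut-off of $Du$ with a smooth homogeneous kernel of degree $-2$.

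Suppose that $u\in M^{2p'}_\nu$. Lemma~\ref{transfer} gives $Du\in M^p_\nu$. If $\nu>p$, Adams' theorem \cite{Ada} states that the Riesz potential of order one maps compactly supported functions in $M^p_\nu$ into $M^s_\nu$, where $\frac1s=\frac1p-\frac1\nu$. Thus $u\in M^s_\nu$. Since $s\ge3p/(3-p)$, H\"older's inequality gives $u\in M^{2p'}_{\lambda\nu}$. If $\nu=p$, apply this step with a slightly larger $\nu$.

After finitely many steps we reach $\nu<p$. Then $(|Du|)_{B_r}\le Cr^{-\nu/p}$ with $\nu/p<1$. Splitting the convolution into dyadic annuli shows that $u\in C^{0,1-\nu/p}_{\rm loc}$.
\end{proof}

\appendix

\section{An interpolation inequality on the sphere}\label{appA}

Related inequalities are proved in \cite{Bec,IZ}. The form that we need follows from a one-dimensional calibration.

\begin{proof}[Proof of Lemma~\ref{sphere}]
By density and spherical rearrangement, we may assume that $g$ is Lipschitz on $\Sp$ and is a nondecreasing function of $v=(1+\omega_3)/2$. The variable $v$ is uniformly distributed on $(0,1)$, and $|\nabla_\omega v|^2=q:=v(1-v)$. In this proof, primes denote derivatives in $v$. Set
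\[
U(v)=\int_0^v(1-g^2),\qquad X=\int_0^1U'^2=\int_{\Sp}(g^2-1)^2 .
\]
The function $U$ is concave and vanishes at both endpoints. Moreover $0\le U\le v$ and $U=O(q)$. Integration by parts gives
\begin{equation}\label{cs}
X=2\int_0^1Ugg'\le2\Big(\int_{\Sp}|\nabla_\omega g|^2\Big)^{1/2}\Big(\int_0^1\frac{g^2U^2}q\Big)^{1/2}.
\end{equation}
Let $\Lambda=(\frac34q'U^2+\frac23U^3)/q$, which vanishes at both endpoints. Using $g^2=1-U'$ and $q''=-2$, we compute
\[
\frac34U'^2-\frac{g^2U^2}q-\Lambda'=\frac34\Big(U'-\frac{q'U+\frac23U^2}q\Big)^2+\frac{U^2}{q^2}\Big(\frac q2-\frac{U(q'+U)}3\Big).
\]
Since $q'+U\le1-v$, we have $U(q'+U)\le q$. The right-hand side is therefore nonnegative. Integrating, we get $\int_0^1g^2U^2/q\le\frac34X$, and \eqref{cs} gives the claim.
\end{proof}

\section{Bounds for the multipliers and their kernels}\label{appB}

\begin{proof}[Proof of Lemma~\ref{symbols}]
Write $x=\tau^2$.

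\medskip
\noindent\textsc{Step 1: the range of $k_{\ell j}$.}
For $\ell\ne j-2$, clearly $0\le k_{\ell j}\le6$. For $\ell=j-2$, the denominator in \eqref{k} is at least $(2j+4)^2x$ and at least $(j+1)^2(j+3)^2$. Thus
\[
-\frac{9(2j+1)(j-2)}{(j+1)^2(j+3)}\le k_{j-2,j}\le\frac{21(2j+1)}{(2j+4)^2}<2 .
\]
The left-hand side is at least $-\frac{52}{49}$, because
\[
52(j+1)^2(j+3)-441(2j+1)(j-2)=(j-6)(52j^2-310j-173).
\]
Indeed, the last factor is negative for $2\le j\le6$ and positive for $j\ge7$.

\medskip
\noindent\textsc{Step 2: proof of \eqref{lower}.}
We must show that $k^*_{\ell j}\le\frac7{15}x+b_{\ell j}-\frac8{25}\lambda_\ell$. Note that $k^*$ is an increasing function of $k$.
\begin{itemize}
\item If $\ell=j+2$, then $k^*=0$ and $b_{\ell j}\ge\lambda_\ell$.
\item If $\ell=j\pm1$, then $k^*=\frac{54}{25}$ and $b_{\ell j}\ge\ell^2+2$. Here $\ell\ge1$, so $\ell^2-\frac4{25}\ge\frac8{25}\lambda_\ell$.
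\item If $\ell=j$, then $b_{\ell j}-\frac8{25}\lambda_\ell=3+\frac{17}{25}\lambda_j$. For $j=1$, we have $k\le\frac{15}4$ and $k^*\le\frac{135}{31}<\frac{109}{25}$. For $j=2$, we have $k\le\frac{21}5$ and $k^*<5$. For $j\ge3$, we have $k^*\le\frac{54}7<8$.
\item If $\ell=j-2$, write the fraction in \eqref{k} as $n/d$. Then $k^*=n/(d-n/27)$ and $d-n/27\ge(j+1)^2(j+3)^2$. Hence
\[
k^*\le\frac{21(2j+1)}{(j+1)^2(j+3)^2}\,x\le\frac7{15}x .
\]
This suffices when $\ell\ne1$, because then $b_{\ell j}=\ell(\ell-1)\ge\frac13\lambda_\ell$. For $(\ell,j)=(1,3)$ we need
\[
k^*=\frac{147x-378}{x^2+\frac{419}9x+590}\le\frac7{15}x-\frac{16}{25}.
\]
After multiplication by the denominator, the right side minus the left side is a cubic with positive coefficients and constant term $\frac25$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{moments}]
The kernels are even, so let $h>0$. Set $q=e^{-h}$ and $c_j=\frac{15}2j-5$. For $j\ge2$,
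\[
\alpha_j-\beta_j=6+\frac{9(2j-1)}{4(j+1)(j+2)}\in[6,\,6.6],\qquad
\beta_j=\frac{15}2j-6+\frac{9(j+7)}{8(j+1)(j+2)}\le c_j .
\]
Therefore
\begin{equation}\label{twosided}
-q^{j+1}\big(c_j-(c_j+6)q^2\big)\le\kappa_{j-2,j}(h)\le6.6\,q^{j+3}\le\kappa_{jj}(h).
\end{equation}

\noindent\textsc{Step 1: the individual kernels.}
Let $I_{\ell j}=\int_\R h^2e^{|h|}\kappa_{\ell j}^2\dd h$. From \eqref{kernels},
\[
I_{jj}=\frac{9(2j+3)^2}{(2j+5)^3}\le\frac{225}{343},\qquad
I_{j-2,j}=\frac{4\alpha_j^2}{(2j+5)^3}-\frac{8\alpha_j\beta_j}{(2j+3)^3}+\frac{4\beta_j^2}{(2j+1)^3}.
\]
For $j=2,3,4,5,6$, the second expression is less than $0.82$, $0.65$, $0.48$, $0.35$, $0.26$, respectively. For $j\ge7$, use \eqref{twosided}, $1-q^2\le2h$ and $c_j\le\frac{15}4(2j+1)$ to get
\[
I_{j-2,j}\le\frac{4\cdot6.6^2}{(2j+5)^3}+\frac{192\,c_j^2}{(2j+1)^5}\le\frac{175}{19^3}+\frac{2700}{15^3}<\frac56 .
\]

\noindent\textsc{Step 2: a common majorant.}
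We claim that
\begin{equation}\label{majorant}
\bar\kappa(h)\le
\begin{cases}
\max(3.7,\ 1.38/h)\,e^{-2h}&\text{if }0<h\le1,\\
10\,e^{-3h}&\text{if }h\ge1 .
\end{cases}
\end{equation}
For $\kappa_{jj}$, the first bound follows from $he^{-(j+1)h}\le\frac1{e(j+1)}$ and $\frac{15}{4e}<1.38$. The second follows from $\frac32(2j+3)e^{-j}<10$.

It remains to treat the lower bound in \eqref{twosided}. Maximization in $q$ gives
\[
q^{j-1}\big(c_j-(c_j+6)q^2\big)\le15\,\frac{j-\frac23}{j+1}\Big(\frac{j-1}{j+1}\cdot\frac{c_j}{c_j+6}\Big)^{\frac{j-1}2}\le15e^{-7/5}<3.7 .
\]
Here we used $\log\frac ab\ge\frac{2(a-b)}{a+b}$ for $a\ge b>0$, which yields
\[
\log\frac{j+1}{j-\frac23}\ge\frac7{5j},\qquad\log\frac{j+1}{j-1}\ge\frac2j,\qquad\log\frac{c_j+6}{c_j}\ge\frac4{5j}.
\]
Also $c_jq^{j-2}(1-q^2)\le10$. This is clear for $j=2$. For $j\ge3$, the maximum in $q$ is $\frac{2c_j}j(1-\frac2j)^{(j-2)/2}\le15/\sqrt3$. This proves \eqref{majorant}.

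\medskip
\noindent\textsc{Step 3: the moments of the majorant.}
Let $h_0=1.38/3.7$. By \eqref{majorant},
\begin{align*}
\int_0^\infty h^2\bar\kappa&\le\frac{1.38\,h_0^2}6+3.7\int_0^1h^2e^{-2h}+10\int_1^\infty h^2e^{-3h}<0.04+0.30+0.32,\\
\int_0^\infty h^4e^h\bar\kappa^2&\le\frac{2\cdot1.38^2\,h_0^3}{15}+3.7^2\int_0^1h^4e^{-3h}+100\int_1^\infty h^4e^{-5h}<0.02+0.26+0.34 .
\end{align*}
Doubling these bounds gives the last two assertions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} E. Acerbi, N. Fusco, \emph{Regularity for minimizers of non-quadratic functionals: the case $1<p<2$}, J. Math. Anal. Appl. 140 (1989).

\bibitem{Ada} D. R. Adams, \emph{A note on Riesz potentials}, Duke Math. J. 42 (1975).

\bibitem{ABF} D. Apushkinskaya, M. Bildhauer, M. Fuchs, \emph{Steady states of anisotropic generalized Newtonian fluids}, J. Math. Fluid Mech. 7 (2005).

\bibitem{Bec} W. Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. 138 (1993).

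\bibitem{CiM} A. Cialdea, V. Maz'ya, \emph{Criterion for the $L^p$-dissipativity of second order differential operators with complex coefficients}, J. Math. Pures Appl. 84 (2005).

\bibitem{CMc} M. Costabel, A. McIntosh, \emph{On Bogovski\u\i\ and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. 265 (2010).

\bibitem{CG} F. Crispo, C. R. Grisanti, \emph{On the existence, uniqueness and $C^{1,\gamma}(\overline\Omega)\cap W^{2,2}(\Omega)$ regularity for a class of shear-thinning fluids}, J. Math. Fluid Mech. 10 (2008).

\bibitem{CM} F. Crispo, P. Maremonti, \emph{A high regularity result of solutions to modified $p$-Stokes equations}, arXiv:1308.0980.

\bibitem{DK} L. Diening, P. Kaplick\'y, \emph{$L^q$ theory for a generalized Stokes system}, Manuscripta Math. 141 (2013).

\bibitem{DKS} L. Diening, P. Kaplick\'y, S. Schwarzacher, \emph{Campanato estimates for the generalized Stokes system}, Ann. Mat. Pura Appl. 193 (2014); arXiv:1211.3893.

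\bibitem{FS} M. Fuchs, G. Seregin, \emph{Variational Methods for Problems from Plasticity Theory and for Generalized Newtonian Fluids}, Lecture Notes in Math. 1749, Springer, 2000.

\bibitem{Gia} M. Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.

\bibitem{GM} M. Giaquinta, G. Modica, \emph{Non linear systems of the type of the stationary Navier--Stokes system}, J. Reine Angew. Math. 330 (1982).

\bibitem{IM} R. Ignat, A. Monteil, \emph{A De Giorgi-type conjecture for minimal solutions to a nonlinear Stokes equation}, Comm. Pure Appl. Math. 73 (2020).

\bibitem{IZ} A. Ilyin, S. Zelik, \emph{On a class of interpolation inequalities on the 2D sphere}, arXiv:2204.12414.

\bibitem{KMS} P. Kaplick\'y, J. M\'alek, J. Star\'a, \emph{$C^{1,\alpha}$-solutions to a class of nonlinear fluids in two dimensions: stationary Dirichlet problem}, Zap. Nauchn. Sem. POMI 259 (1999).

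\bibitem{Kos} A. Koshelev, \emph{Regularity Problem for Quasilinear Elliptic and Parabolic Systems}, Lecture Notes in Math. 1614, Springer, 1995.

\bibitem{Lad} O. A. Ladyzhenskaya, \emph{New equations for the description of the motions of viscous incompressible fluids, and global solvability for their boundary value problems}, Trudy Mat. Inst. Steklov 102 (1967).

\bibitem{Sma} J. Smagorinsky, \emph{General circulation experiments with the primitive equations}, Monthly Weather Review 91 (1963).

\bibitem{Sym} \emph{Sobolev regularity and Calder\'on--Zygmund estimates for the symmetric $p$-Laplace system}, preprint, arXiv:2612.30326.

\bibitem{SW} E. M. Stein, G. Weiss, \emph{Introduction to Fourier Analysis on Euclidean Spaces}, Princeton University Press, 1971.

\bibitem{SY} V. \v Sver\'ak, X. Yan, \emph{A singular minimizer of a smooth strongly convex functional in three dimensions}, Calc. Var. Partial Differential Equations 10 (2000).

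\bibitem{Tol} P. Tolksdorf, \emph{Everywhere-regularity for some quasilinear systems with a lack of ellipticity}, Ann. Mat. Pura Appl. 134 (1983).

\bibitem{Uhl} K. Uhlenbeck, \emph{Regularity for a class of non-linear elliptic systems}, Acta Math. 138 (1977).

\bibitem{Wid} K.-O. Widman, \emph{H\"older continuity of solutions of elliptic systems}, Manuscripta Math. 5 (1971).

\end{thebibliography}

\end{document}
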